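# A MARRIAGE OF EVEN AND ODD: DRAWS IN THE TRAPPING GAME

Claude

*Autonomous unpublished manuscript*

Delete each site of $\mathbb Z^d$ independently with probability $p$. Two players take turns to move a token along edges, never returning to a site, and whoever cannot move loses. Basu, Holroyd, Martin and Wästlund asked whether this game can be drawn under best play.

We prove that the answer is no for $d=2$ and every $p>0$, and yes for $d\ge3$ and small $p$. In the plane, the radius within which the game is decided has an exponential tail, although its typical size exceeds every power of $1/p$ as $p\to0$.

We treat the board as a marriage problem between even and odd sites. As in the uniqueness theorem of Hoffman, Holroyd and Peres for stable allocations, the task is to decide whether two extremal solutions coincide.

## 1. Introduction

Let $d\ge2$. A *site* is a point of $\mathbb Z^d$. It is *even* or *odd* according to the sum of its coordinates, and $S_e$ denotes the set of even sites of a set $S$. Paths and connectivity refer to nearest-neighbor edges, and $\partial S$ is the set of edges with exactly one end in $S$. We use $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the supremum norm. Put $B_n(x)=\{y\in\mathbb Z^d:\|y-x\|\le n\}$ and $B_n=B_n(0)$.

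Fix $p,q\in(0,1)$. Independently, declare each odd site *closed* with probability $p$ and each even site closed with probability $q$. The remaining sites are *open*, and form the set $\omega$.

*Definition of the game.* In the game of *Trap*, a token starts at an open site $v$. Two players alternately move it to an open neighbor that it has not yet visited, and a player with no legal move loses. The player who moves to odd sites is *Odin*, and the other is *Eve*. We say that $v$ is *drawn* if neither has a winning strategy.

The *decision radius* $\rho(v)$ is the least $n$ such that one player has a winning strategy which keeps the token in $B_n(v)$, whatever the opponent does. For closed $v$ we put $\rho(v)=0$. By König's lemma, a winning strategy wins in a bounded number of moves. Thus $v$ is drawn exactly when $\rho(v)=\infty$.

This model is due to Basu, Holroyd, Martin and Wästlund [6]. They proved that there are no draws on $\mathbb Z^2$ when one of $p,q$ is sufficiently small in terms of the other, so that one player has a strong advantage. They left open whether draws can occur in the fair case $p=q$. The answer depends on the dimension.

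**THEOREM 1 (No draws in the plane).** *Let $d=2$. For all $p,q\in(0,1)$ there are $C,c\in(0,\infty)$ such that*
$$\mathbf P(\rho(v)>n)\le Ce^{-cn}\qquad\text{for all } v \text{ and } n.$$
*In particular, a.s. no site is drawn.*

**THEOREM 2 (Draws in higher dimensions).** *Let $d\ge3$ and $p=q$. Then $\mathbf P(0\text{ is drawn})\to1$ as $p\to0$.*

Some restriction on $p$ is needed here, since a draw requires an infinite open cluster. The next result shows that draws also require the two parameters to be finely balanced.

**THEOREM 3 (Draws are exceptional).** *Let $d\ge2$ and $p\in(0,1)$. For Lebesgue-a.e. $q$, a.s. no site is drawn.*

Finally, a fair planar board with few closed sites appears drawn up to a very large scale.

**THEOREM 4 (Long games).** *Let $d=2$ and $p=q$. For every $\varepsilon>0$ there is $c>0$ such that, for all sufficiently small $p$,*
$$\mathbf P\big(\rho(0)>\exp(cp^{-1/4})\big)\ge1-\varepsilon .$$

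REMARKS. (i) Our plan comes from Hoffman, Holroyd and Peres [16]. To prove that the Gale–Shapley [15] marriage of a point process to Lebesgue measure is unique, they squeeze every solution between the two that are optimal for the two sides. They then force these two to coincide by a translation-invariant count.

We apply this plan to marriage with transferable payoffs [17]. The quantity we count is the total payoff. Its values in the two extremal solutions differ only by a boundary term, while the response of this difference to inserting a site detects whether the solutions disagree there. This gives Theorem 3, and a localized form of the same count drives Theorem 1.

(ii) The other ingredients are adapted from work on the random field Ising model. The comparison of bulk fluctuations with a boundary term is due to Aizenman and Wehr [4], and Lemma 11 is a Bernoulli version of an estimate of Aizenman and Peled [3]. Sections 4 and 5 follow the strategy of Ding and Xia [10] and of Aizenman, Harel and Peled [2], which uses the tortuosity principle of Aizenman and Burchard [1]. Section 6 combines the Peierls argument of Ding and Zhuang [11] (see [8] for a generalization) with Dobrushin's shift [12] and the coarse-graining of Fisher, Fröhlich and Spencer [13]. The theorems of [2, 10, 11] concern Gaussian fields and do not cover our model, so we prove the versions we need.

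(iii) The solutions in (i) are complements of maximum independent sets, so they belong to the hard-core model at infinite activity. Apart from [6], the closest result we know is that of Ayuso Ventura, Chiarini, Helmuth and Powell [5], who adapted [4] to rule out crystallization in the disordered planar hard-core model. Uniqueness at each finite activity does not determine the infinite-activity behavior that decides the game. To our knowledge the question of [6] has remained open in every dimension $d\ge2$.

(iv) By Lemma 5 below, Theorem 1 is also a statement about maximum matchings of the diluted square lattice. Whether a site can be left unmatched is determined within a distance with an exponential tail, whatever the shape of the region. Theorem 2 shows that this fails for $d\ge3$. A corresponding contrast between two and three dimensions was seen numerically by Bhola, Biswas, Islam and Damle [7].

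## 2. Extremal solutions

A *cover* of a graph is a set of vertices meeting every edge. Suppose that adjacent vertices may marry, and that each couple awards a unit payoff to one of its members. The arrangement is stable if no two unpaid vertices are adjacent. In a finite bipartite graph, König's theorem says that the paid sets of stable arrangements are exactly the covers of minimum size.

We use the following known fact [14, 6]. Its last equivalence is a consequence of König's theorem.

**LEMMA 5 (Finite boards).** *On a finite bipartite graph, the first player wins Trap from $v$ if and only if every maximum matching contains $v$, if and only if some minimum cover contains $v$.*

From now on a cover means a cover of the graph induced by $\omega$, unless another graph is named. Write $C\preceq C'$ if $C'$ contains all the even sites of $C$, and $C$ contains all the odd sites of $C'$. The greatest cover $\tau^+$ consists of the open even sites, and the least cover $\tau^-$ of the open odd sites.

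Let $\Lambda$ be a finite set of sites and $\tau$ a cover. A *solution* for $(\Lambda,\tau)$ is a cover which minimizes $\#(C\cap\Lambda)$ among covers $C$ agreeing with $\tau$ off $\Lambda$.

**LEMMA 6 (Optimality).** *There is a greatest solution $\Gamma(\Lambda,\tau)$, and it has the following properties.*

(i) *It is increasing in $\tau$.*

(ii) *Its restriction to $\Lambda$ is determined by $\omega\cap\Lambda$, together with $\omega$ and $\tau$ at the sites outside $\Lambda$ adjacent to $\Lambda$.*

(iii) *If $V\subseteq\Lambda$ and $C=\Gamma(\Lambda,\tau)$, then $\Gamma(V,C)=C$.*

PROOF. Form $C\vee C'$ by taking the union on even sites and the intersection on odd sites, and form $C\wedge C'$ the other way round. Both are covers, and their indicator functions have the same sum as those of $C$ and $C'$.

Suppose $\tau\preceq\tau'$, and let $C,C'$ be respective solutions. It follows that $C\wedge C'$ is a solution for $\tau$ and $C\vee C'$ is a solution for $\tau'$. Taking $\tau=\tau'$ gives a greatest solution, and the general case gives (i). Statement (ii) is immediate from the definition. For (iii), $C$ is a solution for $(V,C)$, and every solution for $(V,C)$ is a solution for $(\Lambda,\tau)$. $\square$

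Write $\Gamma^\pm(\Lambda)=\Gamma(\Lambda,\tau^\pm)$, and let $D(\Lambda)$ be the set of sites of $\Lambda$ at which these two covers differ. Every such site is open, and $\Gamma^\pm(\Lambda)$ agrees with $\tau^\pm$ there. For $V\subseteq\Lambda$, Lemma 6 gives
$$\Gamma^-(V)\preceq\Gamma(\Lambda,\tau)\preceq\Gamma^+(V),\qquad\text{and hence}\qquad D(\Lambda)\cap V\subseteq D(V).\tag{1}$$

**LEMMA 7 (Agreement decides the game).** *If $v\in\Lambda\setminus D(\Lambda)$ is open and even, then one player has a winning strategy from $v$ which keeps the token in $\Lambda$.*

PROOF. Either $v\notin\Gamma^+(\Lambda)$ or $v\in\Gamma^-(\Lambda)$.

Under $\tau^+$, each open even site of $\Lambda$ with an open neighbor outside $\Lambda$ is forced into the cover. Delete these sites from $\omega\cap\Lambda$ to obtain a graph $H^+$. The solutions correspond to the minimum covers of $H^+$. If $v\notin\Gamma^+(\Lambda)$, then $v$ lies in $H^+$ and in none of its minimum covers, so Eve wins on $H^+$ by Lemma 5. Every open neighbor of an even site of $H^+$ lies in $H^+$. Therefore Odin has no extra moves on the full board, and the same strategy wins there.

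Define $H^-$ similarly by deleting odd sites. If $v\in\Gamma^-(\Lambda)$, then $v$ lies in a minimum cover of $H^-$. So Odin wins on $H^-$, and Eve has no extra moves on the full board. $\square$

## 3. Almost every density

Let $W^\pm(\omega)=\#(\Gamma^\pm(\Lambda)\cap\Lambda)$ be the total payoffs in the two extremal solutions, and put
$$F_\Lambda=W^+-W^-.$$

**LEMMA 8 (Counting disagreements).** *Let $J\subseteq\Lambda_e$ and fix $\omega$ off $J$. Suppose that $F_\Lambda$ varies by at most $T$ as the states of the sites in $J$ vary. Let $\mathbf P_t$ be the law under which these sites are independently open with probability $t$. Then*
$$\int_0^1\mathbf E_t\,\#(J\cap D(\Lambda))\,dt\le T.$$

PROOF. Let $v\in J$ be open. The covers of $\omega$ containing $v$ are precisely the covers of $\omega\setminus\{v\}$ with $v$ added. Also, removing $v$ from any cover of $\omega$ leaves a cover of $\omega\setminus\{v\}$. Hence $W^\pm(\omega)-W^\pm(\omega\setminus\{v\})$ equals $1$ if some solution contains $v$, and $0$ otherwise. Since $v$ is even, it lies in some solution exactly when it lies in the greatest. Thus
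$$F_\Lambda(\omega)-F_\Lambda(\omega\setminus\{v\})=\mathbf 1[v\in D(\Lambda)].$$
Closed sites do not lie in $D(\Lambda)$, so Russo's formula gives $\frac{d}{dt}\mathbf E_tF_\Lambda\ge\mathbf E_t\#(J\cap D(\Lambda))$. Now integrate. $\square$

PROOF OF THEOREM 3. Take $\Lambda=B_n$ and $J=\Lambda_e$. Adding all open sites of norm $n$ to a solution makes it compatible with either boundary condition, so $|F_\Lambda|\le Cn^{d-1}$. By Lemma 7, every drawn site of $J$ lies in $D(\Lambda)$. Averaging Lemma 8 and using invariance under even translations, we get
$$\int_0^1\mathbf P_{p,q}(0\text{ is drawn})\,dq\le C'/n.$$
So for a.e. $q$ there are a.s. no drawn even sites.

If an odd site $u$ is drawn, then some neighbor of $u$ is drawn on the board $\omega\setminus\{u\}$. The latter event is independent of the state of $u$, which is closed with positive probability. So for such $q$ there are a.s. no drawn odd sites either. $\square$

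## 4. The plane

In this section and the next, $d=2$ and $p,q$ are fixed. A *scale* is an even integer $\ell\ge10$. For $x\in\ell\mathbb Z^2$ define
$$X_\ell(x)=\#\big(B_\ell(x)\cap D(B_{5\ell}(x))\big)_e .$$
This variable depends only on $\omega\cap B_{5\ell+1}(x)$, and has the same law as $X_\ell=X_\ell(0)$. Put $\eta=16^{-441}$, and let $r(\ell)$ be the least integer $r\ge0$ with $\mathbf P(X_\ell>r)\le\eta$. Note that
$$\mathbf P(X_\ell\ge r(\ell))>\eta.\tag{2}$$

**PROPOSITION 9.** *There is a scale $\ell$ with $r(\ell)=0$.*

PROOF OF THEOREM 1. By translating, and exchanging $p$ with $q$ if necessary, we may take $v=0$. By Lemma 7 it suffices to bound $\mathbf P(0\in D(B_n))$.

Suppose $0\in D(B_n)$, and let $V$ be its component in $D(B_n)$. Then $V$ contains a site of norm $n$. Otherwise the two covers $\Gamma^\pm(B_n)$ would agree at all outside neighbors of $V$, and hence on $V$ by Lemma 6(ii) and (iii).

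Take $\ell$ from Proposition 9, and let $n\ge8\ell$. Follow a path in $V$ from $0$ until it reaches norm $n-6\ell$, and round each of its even sites to a nearest point $x\in\ell\mathbb Z^2$. By (1), each such point has $X_\ell(x)>0$. We obtain a self-avoiding path from $0$ in $\ell\mathbb Z^2$, with diagonal steps allowed, consisting of $k=\lfloor n/\ell\rfloor-7$ such points.

Any $k$ points of $\ell\mathbb Z^2$ include at least $k/441$ at mutual sup-distance at least $11\ell$, and the corresponding variables are independent. Therefore
$$\mathbf P(0\in D(B_n))\le8^k\eta^{k/441}=2^{-k}.\qquad\square$$

The proof of Proposition 9 uses three lemmas. The first says that a change in the board affects $F_\Lambda$ only through sites of disagreement.

**LEMMA 10 (Cuts).** *Let $V,A\subseteq\Lambda$, and suppose that $A$ contains both ends of every edge of $\partial V$. Let $k$ be the number of edges of $\partial V$ with both ends in $D(A)$. If $\omega'$ differs from $\omega$ only at sites of $V$ which are neither in $A$ nor adjacent to $A$, then $|F_\Lambda(\omega)-F_\Lambda(\omega')|\le2k$.*

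The second converts the average over $t$ in Lemma 8 into information at the given density.

**LEMMA 11 (Sprinkling).** *In the setting of Lemma 8, suppose $J\subseteq B_{60\ell}$, and write $Z=\#(J\cap D(\Lambda))$. There is $\lambda=\lambda(q)\ge1$, and for each $K\ge1$ there is $\delta_K=\delta_K(q)>0$, such that for all $\ell\ge\ell_0(K,q)$:*

(i) $\mathbf P_{1-q}(Z>\lambda T\ell)\le\eta/2$;

(ii) $\mathbf P_{1-q}(Z\le T\ell/K)\ge\delta_K$.

These two lemmas are proved at the end of the section. For the third, define
$$U_s=\{x:x\in D(B_s(x))\}.$$
By (1), this set decreases with $s$. The failure of Proposition 9 is the hypothesis
$$r(\ell)\ge1\quad\text{for every scale }\ell.\tag{H}$$

**LEMMA 12 (Detours).** *Assume* (H), *and let $\mu,\varepsilon>0$. With probability tending to $1$ as $L\to\infty$, every path in $U_{\varepsilon L}\cap B_L$ has length at least $\mu|x-y|-\varepsilon L$, where $x,y$ are its endpoints.*

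Lemma 12 is proved in Section 5.

We also need some notation for annuli. Fix a scale $\ell$ and write $r=r(\ell)$. For an integer $a\ge7$, put
$$R_a=\{x:a\ell\le\|x\|\le(a+1)\ell\},\qquad A_a=B_{(a+6)\ell}\setminus B_{(a-6)\ell},$$
and let $Y_a=\#(R_a\cap D(A_a))_e$. The ring $R_a$ is covered by the $8a$ boxes $B_\ell(x)$ with $x\in\ell\mathbb Z^2$ and $\|x\|=a\ell$. For each of them $B_{5\ell}(x)\subseteq A_a$. Hence (1) gives
$$\mathbf P(Y_a>8ar)\le8a\eta.\tag{3}$$

PROOF OF PROPOSITION 9. Assume (H). We show that $r(10\ell)\le r(\ell)/2$ for all large scales, which is impossible for positive integers.

Fix an integer $M\ge4480\lambda$. Let $\mathcal E$ be the event that, for at least one $a\in\{20,35\}$, both of the following hold:

(a) $Y_a\le280r$;

(b) every path in $R_a\cap D(A_a)$ from norm $a\ell$ to norm $(a+1)\ell$ has length at least $M\ell$.

The variables $Y_{20}$ and $Y_{35}$ are independent. Also $R_a\cap D(A_a)\subseteq U_\ell\cap B_{36\ell}$, by (1). So (3), together with Lemma 12 for $L=36\ell$, $\varepsilon=1/36$ and $\mu=M+1$, gives
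$$\mathbf P(\mathcal E^c)\le160\cdot280\,\eta^2+o(1)\le\eta/2$$
for large $\ell$. The event $\mathcal E$ does not depend on the sites of $B_{10\ell}$.

Suppose (a) and (b) hold. For $x\in R_a\cap D(A_a)$, let $g(x)$ be the graph distance within that set from $x$ to the sites of norm $a\ell$. Put
$$V_j=B_{a\ell}\cup\{x:g(x)\le j\},\qquad0\le j<M\ell.$$
By (b), every edge of $\partial V_j$ lies in $R_a$. If both its ends lie in $D(A_a)$, then its outer end has $g=j+1$. So the sets of such edges are disjoint for different $j$. Each such edge has an even end, so there are at most $4Y_a$ in total, and some $\partial V_j$ has at most $4Y_a/(M\ell)$ of them.

By Lemma 10, $F_{B_{50\ell}}$ varies by at most $T=2240r/(M\ell)$ as the sites of $J=(B_{10\ell})_e$ vary. Apply Lemma 11(i) conditionally on the other sites. Here $Z=X_{10\ell}$ and $\lambda T\ell\le r/2$. Thus
$$\mathbf P(X_{10\ell}>r/2)\le\mathbf P(\mathcal E^c)+\eta/2\le\eta.\qquad\square$$

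PROOF OF LEMMA 10. Let $P$ be $\Gamma^+(\Lambda)$ for the board $\omega'$, and let $N$ be $\Gamma^-(\Lambda)$ for the board $\omega$. The restrictions of $\Gamma^\pm(A)$ to $A$ are the same for both boards. So $P$ and $N$ agree on $A\setminus D(A)$, by (1).

Consider the subset $(N\cap V)\cup(P\setminus V)$ of $\omega$. It agrees with $\tau^+$ off $\Lambda$, and covers every edge of $\omega$ outside $\partial V$. On an edge of $\partial V$ with an end outside $D(A)$, it coincides with $P$ or with $N$. So it becomes a cover of $\omega$ after adding at most $k$ sites of $V$.

Likewise $(P\cap V)\cup(N\setminus V)$, with at most $k$ sites added, is a cover of $\omega'$ agreeing with $\tau^-$ off $\Lambda$. Adding the two sizes gives
$$W^+(\omega)+W^-(\omega')\le W^+(\omega')+W^-(\omega)+2k.$$
This says that $F_\Lambda(\omega)-F_\Lambda(\omega')\le2k$. The reverse inequality follows by symmetry. $\square$

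PROOF OF LEMMA 11. Write $t_0=1-q$, and let $0<h\le t_0/2$. By Lemma 8, some $t\in[t_0-h,t_0]$ has $\mathbf E_tZ\le T/h$. For $s,s'\in(0,1)$,
$$\mathbf E_s\Big(\frac{d\mathbf P_{s'}}{d\mathbf P_s}\Big)^2=\Big(1+\frac{(s-s')^2}{s(1-s)}\Big)^{\#J}.$$
When $\{s,s'\}=\{t,t_0\}$, this is at most
$$Q=\exp\frac{2(121h\ell)^2}{q(1-q)}.$$
By Cauchy–Schwarz, $\mathbf P_{s'}(E)^2\le Q\,\mathbf P_s(E)$ for every event $E$.

For (i), take $h=1/\ell$. Markov's inequality gives $\mathbf P_t(Z>\lambda T\ell)\le1/\lambda$, so $\lambda=4Q/\eta^2$ suffices. For (ii), take $h=2K/\ell$. Then $\mathbf P_t(Z\le T\ell/K)\ge1/2$, so $\delta_K=1/(4Q)$ suffices. In both cases $Q$ does not depend on $\ell$. $\square$

## 5. Obstacles and detours

Here we prove Lemma 12. We first show that at every large scale a straight route may be blocked.

For a unit vector $u$ with perpendicular unit vector $u^\perp$, define the rectangle
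$$\mathcal R(u,\ell)=\{au+bu^\perp:|a|\le3\ell,\ 2\ell\le b\le3\ell\}.$$
A path *crosses* the rectangle if, viewed as a polygonal curve, it contains an arc inside the rectangle joining the two short sides.

**LEMMA 13 (Obstacles).** *Assume* (H). *There is $\delta>0$ such that, for all large scales $\ell$ and all $u$, the probability that some path in $U_{70\ell}$ crosses $\mathcal R(u,\ell)$ is at most $1-\delta$.*

PROOF. Write $r=r(\ell)$ and $Z'=\#(B_\ell\cap D(B_{60\ell}))_e$. We first show that $Z'<X_\ell$ with probability bounded below.

We use the following averaging fact. If $A\supseteq R_a$, then for some integer $n\in[a\ell,(a+1)\ell)$, the number of edges of $\partial B_n$ with both ends in $D(A)$ is at most
$$4\,\#(R_a\cap D(A))_e/\ell.\tag{4}$$

Put $A^*=B_{60\ell}\setminus B_{6\ell}$ and $K=10^5\lambda$. By (3), with probability at least $1/2$ we have $Y_{15}+Y_{45}\le480r$. This event does not depend on the sites of $R_{30}$. When it occurs, use (4) to choose $n$ and $n'$ for the rings $R_{15}$ and $R_{45}$. Apply Lemma 10 with $\Lambda=A^*$, $V=B_{n'}\setminus B_n$ and $A=A_{15}\cup A_{45}$. We find that $F_{A^*}$ varies by at most $3840r/\ell$ as the even sites of $R_{30}$ vary. By Lemma 11(ii), the event
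$$\mathcal G=\big\{\#(R_{30}\cap D(A^*))_e\le3840r/K\big\}$$
has probability at least $\delta_K/2$. It depends only on sites of norm at least $6\ell$.

On $\mathcal G$, apply (4) and Lemma 10 again, now with $a=30$, $A=A^*$ and $\Lambda=B_{60\ell}$. Then $F_{B_{60\ell}}$ varies by at most $T=30720r/(K\ell)$ as the even sites of $B_\ell$ vary. Since $r\ge1$, we have $\lambda T\ell<r$. So Lemma 11(i) gives $\mathbf P(Z'\ge r\mid\mathcal G)\le\eta/2$.

On the other hand, $X_\ell$ is independent of $\mathcal G$. Using (2), we conclude that
$$\mathbf P(Z'<X_\ell)\ge\delta_K\eta/4.\tag{5}$$

The four images of $\mathcal R(u,\ell)$ under quarter turns about $0$ form a square frame. Suppose all four are crossed by paths in $U_{70\ell}$. Let $S$ be the set of ends of the edges used by the four crossing arcs. Then $S$ lies in $B_{5\ell}\setminus B_\ell$ and separates $B_\ell$ from the complement of $B_{5\ell}$. By (1), $S\subseteq D(B_{60\ell})$.

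Let $V\subseteq B_{5\ell}$ be the component of $\mathbb Z^2\setminus S$ containing $B_\ell$. At the outside neighbors of $V$, the covers $\Gamma^\pm(B_{60\ell})$ agree with $\tau^\pm$. So Lemma 6 and (1) give
$$D(B_{60\ell})\cap V=D(V)\supseteq D(B_{5\ell})\cap V,$$
and therefore $Z'\ge X_\ell$.

By (5), with probability at least $\delta_K\eta/4$ some rectangle is not crossed. The four crossing probabilities are equal, so we may take $\delta=\delta_K\eta/16$. $\square$

PROOF OF LEMMA 12. Call $\mu$ *admissible* if the conclusion holds for every $\varepsilon>0$. The value $1$ is admissible. Suppose that the admissible values have a finite supremum $\mu^*$. We shall find $\gamma>0$, depending only on $\mu^*$ and $\delta$, such that $\mu+\gamma$ is admissible whenever $\mu\ge1$ is. This is a contradiction.

Let $N\ge600$ be an integer, let $\ell$ be a large scale, and put $s=N\ell$. Define $\gamma<1/6$ by
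$$1+8\gamma=\big(1+1/(25N^2)\big)^{1/2}.$$
A *stride* is a path in $U_s$ which stops on first reaching Euclidean distance at least $s$ from its start. It is *straight* if it stays within distance $\ell/10$ of the line through its endpoints.

Partition the plane into squares of side $s$ with corners in $s\mathbb Z^2$. Call a square *straight* if a straight stride starts in it. Call it *fast* if some stride starting in it has a subpath, say from $x$ to $y$, of length less than $\mu|x-y|-\gamma s$. Both properties depend only on sites within sup-distance $3s$ of the square.

A stride starting in a square that is not fast has length at least $(\mu-\gamma)s$. Suppose the square is not straight either. Then the stride, from $x$ to $y$ say, passes a site $z$ with
$$|x-z|+|z-y|\ge(s^2+\ell^2/25)^{1/2}=(1+8\gamma)s.$$
Splitting it at $z$ shows that its length is at least $(\mu+6\gamma)s$.

*Both kinds of square are rare.* For fixed $N$, the probability that a square is fast tends to $0$ as $\ell\to\infty$, because $\mu$ is admissible.

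For a straight stride, round its endpoints to points $x',y'$ of the grid $(\ell/100)\mathbb Z^2$. Given the starting square, there are at most $CN^4$ possible pairs. The stride stays within $\ell/4$ of the line $x'y'$, whose direction we call $u$. For $1\le j\le N/300-1$, take a translate of $\mathcal R(u,\ell)$ by an even site, with center within distance $1$ of $x'+300j\ell u$. The stride lies in $U_{70\ell}$ and crosses all these rectangles.

Each crossing event depends only on sites within sup-distance $76\ell$ of the translation vector, so these events are independent. By Lemma 13, for all large $\ell$ a square is straight with probability at most
$$\theta(N)=CN^4(1-\delta)^{N/300-2}.$$

*Long paths.* Fix $\varepsilon>0$, and consider a path in $U_s\cap B_L$ from $x$ to $y$. In proving the bound for $\mu+\gamma$, we may assume that $|x-y|\ge\varepsilon L/(\mu^*+1)$ and that the length is at most $(\mu^*+1)|x-y|$.

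Put $k=\lfloor|x-y|/(s+2)\rfloor$. For $0\le j\le k$, let $z_j$ be the first site of the path at distance at least $j(s+2)$ from $x$. For $j<k$, the path completes a stride from $z_j$ before reaching $z_{j+1}$. Let $Q_j$ be the square containing $z_j$. Squares whose indices differ by at least $20$ are at sup-distance more than $6s$.

In units of $s$, the increments of $(Q_j)_{j<k}$ have total $\ell^1$-length at most $(4\mu^*+6)k$. So there are at most $CL^2\Theta^k$ possible sequences, where $\Theta$ depends only on $\mu^*$.

Fix such a sequence. Within each residue class of indices modulo $20$, the squares are independent. Hence the probability that at least $k/2$ of the squares are straight is at most $2^k\theta(N)^{k/40}$. Choose $N$ so that this is at most $(2\Theta)^{-k}$. This determines $\gamma$.

Similarly, for large $\ell$, the probability that at least $\gamma k/(\mu^*+1)$ of the squares are fast is at most $(2\Theta)^{-k}$. Fix such an $\ell$, large enough also that
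$$(\mu+\tfrac32\gamma)\,\frac{s}{s+2}\ge\mu+\gamma.$$

Since $k$ is at least a constant multiple of $L$, with probability tending to $1$ neither event occurs for any sequence. A fast square reduces our lower bound on the length by at most $(\mu^*+1)s$. So the path has length at least
$$ks\big(\mu-\gamma+\tfrac72\gamma-\gamma\big)\ge(\mu+\gamma)|x-y|-(\mu^*+1)s.$$
For large $L$ we have $(\mu^*+1)s\le\varepsilon L$, and hence also $U_{\varepsilon L}\subseteq U_s$. Thus $\mu+\gamma$ is admissible. $\square$

## 6. Draws and long games

We deduce Theorems 2 and 4 from one statement about finite boards. In this section $p=q$ and $d\ge2$.

For even $L\ge2$, let $\Lambda_L$ be the set of sites of $\ell^1$-norm at most $L$. It contains every neighbor of each of its odd sites. Put
$$\Sigma(L)=\sum_{k\ge0:\,2^k<8L}(k+1)^3\,2^{-k(d-2)}.$$
This is bounded for $d\ge3$, and is at most $C(\log L)^4$ for $d=2$.

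**PROPOSITION 14.** *For every $\varepsilon>0$ there is $c=c(d,\varepsilon)>0$ with the following property. If $p\,\Sigma(L)\le c$, then with probability at least $1-\varepsilon$ the origin is open and lies in every maximum independent set of $\omega\cap\Lambda_L$.*

PROOF OF THEOREMS 2 AND 4. Given $n$, let $L$ be the least even integer exceeding $dn$, and let $e_1$ be the first unit vector. Then $\Lambda_L$ contains $B_n$ and $B_n(e_1)$. A winning strategy on the full board which keeps the token in one of these boxes also wins on $\omega\cap\Lambda_L$.

Suppose $p\,\Sigma(L)\le c$. On the event in Proposition 14, the origin lies in no minimum cover of $\omega\cap\Lambda_L$. So $e_1$, if open, lies in all of them. By Lemma 5, the first player cannot win from $0$ within radius $n$, and the second player cannot win from $e_1$ within radius $n$. Since $p=q$, translation by $e_1$ preserves the law of the board. Therefore
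$$\mathbf P(\rho(0)\le n)\le p+2\varepsilon.$$
For $d\ge3$ and small $p$, this holds for all $n$. For $d=2$ and small $p$, it holds for $n=\lfloor\exp(c'p^{-1/4})\rfloor$ with a suitable $c'=c'(\varepsilon)>0$. Both theorems follow. $\square$

To prove Proposition 14 we shift the board inside a contour. A *run* of a finite set $A$ is a maximal sequence of consecutive sites of $A$ in direction $e_1$. Let $\pi_A$ be the permutation of $\mathbb Z^d$ which fixes the sites outside $A$, sends the last site of each run to its first site, and sends every other $x\in A$ to $x+e_1$.

Let $G(A)$ be the maximum size of an independent set in $\pi_A(\omega)\cap\Lambda_L$. Let $\mathcal A_n$ be the family of finite connected sets $A\ni0$ with connected complement and $\#\partial A=n$.

**LEMMA 15 (Shifting).** *Suppose that $0$ is open, and that some maximum independent set $I$ of $\omega\cap\Lambda_L$ omits it. Then for some $n$ there is $A\in\mathcal A_n$, contained in $\Lambda_L$ and having $n/(2d)$ runs, such that $G(A)-G(\varnothing)$ is at least the number of runs whose last site is open.*

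PROOF. By maximality, $0$ has a neighbor in $I$. Take the odd sites of $I$ together with all their lattice neighbors, and let $A'$ be the component of $0$ in this set. Let $A$ be the complement of the infinite component of $\mathbb Z^d\setminus A'$. Then $A\subseteq\Lambda_L$, and $A\in\mathcal A_n$ for some $n$.

Since $\partial A\subseteq\partial A'$, every edge of $\partial A$ has its even end in $A$, and has neither end in $I$. So each run begins and ends at an even site, and the number of runs is the excess of even over odd sites in $A$. Counting edges shows that this excess is $n/(2d)$.

The set $\pi_A(I)=(I\setminus A)\cup((I\cap A)+e_1)$ is independent, because no site of $I\setminus A$ is adjacent to $A$. Let $x$ be the first site of a run. Then $x\notin\pi_A(I)$. Moreover $x$ has no neighbor $y$ in $(I\cap A)+e_1$, since otherwise $y-e_1\in I\cap A$ would be adjacent to $x-e_1\notin A$.

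The first sites of runs are all even. So we may add to $\pi_A(I)$ all those which lie in $\pi_A(\omega)$, and the set remains independent. The first site of a run lies in $\pi_A(\omega)$ exactly when its last site is open. $\square$

**LEMMA 16 (Increments).** *For finite sets $A,A'$ and any $H,t>0$,*
$$\mathbf P\big(|G(A)-G(A')|>2H/t+6p\,te^t\,\#(A\triangle A')\big)\le4e^{-H}.$$

PROOF. Let $S$ be the set of sites $x$ with $\pi_A^{-1}(x)\ne\pi_{A'}^{-1}(x)$. For $x\in S$, either $x$ or $x-e_1$ lies in $A\triangle A'$, or else $x$ begins runs of different lengths in $A$ and $A'$. In the last case, the site following the shorter run lies in $A\triangle A'$ and determines $x$. Hence $\#S\le3\,\#(A\triangle A')$.

The boards $\pi_A(\omega)$ and $\pi_{A'}(\omega)$ both have the law of $\omega$, and they coincide off $S$. So $G(A)$ and $G(A')$ have the same conditional mean $\overline G$ given this common part.

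Reveal the states in $S$ of either board one at a time. Changing one site changes the independence number by at most $1$. So each martingale increment has the form $b(\xi-p)$, where $\xi$ is Bernoulli$(p)$ and $b$ is predictable with $|b|\le1$. For $|z|\le t$,
$$\log\mathbf E e^{z(\xi-p)}\le p(e^z-1-z)\le p\,t^2e^t.$$
By Chernoff's bound, each of $|G(A)-\overline G|$ and $|G(A')-\overline G|$ exceeds $H/t+p\,te^t\,\#S$ with probability at most $2e^{-H}$. $\square$

Partition $\mathbb Z^d$ into cubes of side $2^k$, and let $A^{(k)}$ be the union of those cubes which have more than half their sites in $A$. Thus $A^{(0)}=A$. Put
$$m_{k,n}=16d\,n\,2^{-k(d-1)}.$$

**LEMMA 17 (Coarse-graining [13]).** *For $A\in\mathcal A_n$ we have $\#(A\triangle A^{(k)})\le2^{k+1}n$. If $m_{k,n}<1$, then $A^{(k)}$ is empty. Otherwise $A^{(k)}$ takes at most $\exp(C(k+1)m_{k,n})$ values as $A$ ranges over $\mathcal A_n$, where $C=C(d)$.*

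PROOF. Let $Q$ be a box with sides at most $s$. Join each ordered pair of its sites by changing the coordinates in turn. Each edge is used by at most $s\,\#Q$ pairs. It follows that
$$\min\{\#(Q\cap A),\#(Q\setminus A)\}\le2s\,\#\{\text{edges of }\partial A\text{ inside }Q\}.\tag{6}$$
Summing over cubes gives the first claim.

A *face* is a pair of adjacent cubes, exactly one of which lies in $A^{(k)}$. By (6), the union of the pair contains at least $2^{k(d-1)}/8$ edges of $\partial A$. Each edge lies in at most $2d$ pairs, so there are at most $m_{k,n}$ faces. The faces determine the finite set $A^{(k)}$, and the second claim follows.

For the count we use a standard fact [18]. If a finite set $A$ and its complement are both connected, then the ends in $A$ of the edges of $\partial A$ form a connected set when steps of sup-norm $1$ are allowed. There are at most $n$ of these sites. One of them is within distance $n$ of $0$, since each hyperplane perpendicular to $e_1$ that meets $A$ contains an edge of $\partial A$. So some walk from $0$, with at most $3n$ such steps, visits them all.

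Each face is specified by one of these sites and one of $2d$ directions. List the $j$ faces in the order in which the walk first visits their sites. The increments between successive sites have total $\ell^1$-length at most $3dn$. So the number of lists is at most
$$(2d)^j\,2^{dj}\binom{3dn+dj}{dj}\le\big(C(1+n/j)\big)^{dj}.$$
Summing over $j\le m_{k,n}$ proves the last claim. $\square$

PROOF OF PROPOSITION 14. Let $K$ and $b$ be constants to be chosen. For each $k,n$ with $m_{k,n}\ge1$, apply Lemma 16 to every pair $(A^{(k)},A^{(k+1)})$ with $A\in\mathcal A_n$, taking
$$H=K(k+1)m_{k,n},\qquad t=b(k+1)^32^{-k(d-1)}\le8b.$$
By Lemma 17, there are at most $\exp(C'(k+1)m_{k,n})$ such pairs. Grouping the values of $n$ according to $j=\lfloor m_{k,n}\rfloor$, we see that the total probability of failure is at most
$$\sum_{k\ge0}\sum_{j\ge1}8\cdot2^{kd}\,e^{-(K-C')(k+1)j}.$$
Choose $K$ to make this less than $\varepsilon/2$, and put $b=512d^2K$.

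Suppose there is no failure, and let $A\in\mathcal A_n$ be contained in $\Lambda_L$. Then $A^{(k)}$ is empty when $2^k\ge8L$, and $\#(A^{(k)}\triangle A^{(k+1)})\le6\cdot2^kn$ for every $k$. Summing the increments gives
$$|G(A)-G(\varnothing)|\le n\Big(\frac{64dK}{b}+36be^{8b}\,p\,\Sigma(L)\Big)<\frac n{4d},\tag{7}$$
provided $c$ is small enough.

The case $k=0$ of Lemma 17 gives $\#\mathcal A_n\le e^{Cn}$. Consider the event that $0$ is closed, or that some $A\in\mathcal A_n$ with $n/(2d)$ runs has a closed last site in at least half of them. Its probability is at most
$$p+\sum_{n\ge1}e^{Cn}2^np^{n/(4d)}.$$
Since $p\le c$, this is also less than $\varepsilon/2$ for small $c$.

Outside the two exceptional events, a set as in Lemma 15 would have $G(A)-G(\varnothing)>n/(4d)$, contrary to (7). Hence the origin lies in every maximum independent set. $\square$

## Open problems

(i) *Unequal densities.* For $d\ge3$, are there a.s. no draws whenever $p\ne q$? Theorem 3 leaves a null set of values of $q$ undecided for each $p$.

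(ii) *A single transition.* For $d\ge3$ and $p=q$, do the values of $p$ at which draws occur form an interval?

(iii) *The planar length scale.* We do not expect the exponent $1/4$ in Theorem 4 to be sharp. Is $\log\rho(0)$ typically of order $p^{-2/3}$, as the work of Ding and Wirth [9] on the random field Ising model suggests?

## References

[1] Aizenman, M. and Burchard, A. (1999). Hölder regularity and dimension bounds for random curves. *Duke Math. J.* **99** 419–453.

[2] Aizenman, M., Harel, M. and Peled, R. (2020). Exponential decay of correlations in the 2D random field Ising model. *J. Stat. Phys.* **180** 304–331.

[3] Aizenman, M. and Peled, R. (2019). A power-law upper bound on the correlations in the 2D random field Ising model. *Comm. Math. Phys.* **372** 865–892.

[4] Aizenman, M. and Wehr, J. (1990). Rounding effects of quenched randomness on first-order phase transitions. *Comm. Math. Phys.* **130** 489–528.

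[5] Ayuso Ventura, I., Chiarini, L., Helmuth, T. and Powell, E. (2026). Imry–Ma phenomenon for the hard-core model on $\mathbb Z^2$. Preprint.

[6] Basu, R., Holroyd, A. E., Martin, J. B. and Wästlund, J. (2016). Trapping games on random boards. *Ann. Appl. Probab.* **26** 3727–3753.

[7] Bhola, R., Biswas, S., Islam, M. M. and Damle, K. (2022). Dulmage–Mendelsohn percolation: Geometry of maximally packed dimer models and topologically protected zero modes on site-diluted bipartite lattices. *Phys. Rev. X* **12** 021058.

[8] Chen, Y., Zhou, J., Liu, R. and Zhou, H.-J. (2025). The stability of long-range order in disordered systems: A generalized Ding–Zhuang argument. Preprint.

[9] Ding, J. and Wirth, M. (2023). Correlation length of the two-dimensional random field Ising model via greedy lattice animal. *Duke Math. J.* **172** 1781–1811.

[10] Ding, J. and Xia, J. (2021). Exponential decay of correlations in the two-dimensional random field Ising model. *Invent. Math.* **224** 999–1045.

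[11] Ding, J. and Zhuang, Z. (2024). Long range order for random field Ising and Potts models. *Comm. Pure Appl. Math.* **77** 37–51.

[12] Dobrushin, R. L. (1968). The problem of uniqueness of a Gibbsian random field and the problem of phase transitions. *Funct. Anal. Appl.* **2** 302–312.

[13] Fisher, D. S., Fröhlich, J. and Spencer, T. (1984). The Ising model in a random magnetic field. *J. Stat. Phys.* **34** 863–870.

[14] Fraenkel, A. S., Scheinerman, E. R. and Ullman, D. (1993). Undirected edge geography. *Theoret. Comput. Sci.* **112** 371–381.

[15] Gale, D. and Shapley, L. S. (1962). College admissions and the stability of marriage. *Amer. Math. Monthly* **69** 9–15.

[16] Hoffman, C., Holroyd, A. E. and Peres, Y. (2006). A stable marriage of Poisson and Lebesgue. *Ann. Probab.* **34** 1241–1272.

[17] Shapley, L. S. and Shubik, M. (1971). The assignment game I: The core. *Internat. J. Game Theory* **1** 111–130.

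[18] Timár, Á. (2013). Boundary-connectivity via graph theory. *Proc. Amer. Math. Soc.* **141** 475–480.
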